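\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\lessapprox}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title{On the formation of a cusp in a viscous drop\\ with surface tension}
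\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional free boundary problem for the incompressible Navier--Stokes equations with surface tension. We construct a smooth, simply connected drop whose curvature and velocity become unbounded in finite time. No external force acts, and the boundary never touches itself. The limiting domain has an inward cusp whose leading shape depends only on the material constants. The proof compares flows on different domains by the Piola transformation. This provides divergence-free test functions and estimates that remain effective while the domain degenerates. The singular solution is then selected by a shooting argument.
\end{abstract}

{\bf keywords}: free boundary, Navier--Stokes equations, surface tension, finite-time singularity, Piola transformation, conformal mapping

\section{Introduction}

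The motion of a viscous drop with surface tension is well posed for a short time \cite{So,SS,Sh}. For large plane drops, the breakdown established in the literature is the \emph{splash}, in which two parts of a regular boundary collide. It was constructed without surface tension by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} and by Coutand and Shkoller \cite{CS}. Giga and Gu \cite{GG} recently obtained a self-intersection with surface tension. These results leave open whether the solution can lose its regularity \emph{before} the boundary touches itself.

The theory of creeping flows suggests that capillarity forbids this. A cusp exerts a point force on the liquid and hence induces an infinite velocity \cite{Ri68}. In the steady flow of Jeong and Moffatt \cite{JM} the tip radius is exponentially small but positive. In the exact solutions of Howison and Richardson \cite{HR}, suction produces a cusp when the surface tension is zero, and any positive surface tension suppresses it. More degenerate cusps of Stokes flows are discussed in \cite{Ri97,CH}. All these works neglect inertia.

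Our starting point is a method from fluid-structure interaction. Hundertmark \cite{Hu}, following Guidoboni, Guidorzi and Padula \cite{GGP}, maps two solutions to one fixed domain and corrects their difference by the Piola transformation. The corrected difference is a divergence-free test function, and one obtains continuous dependence on the domain without estimating the pressure. Schwarzacher and Su \cite{SSu} use an infinitesimal form of this correction for a time derivative. We use the method to compare the drop with itself at neighbouring times, and with an explicit flow around a parabola.

\subsection{Mathematical model}

The liquid occupies a bounded, simply connected domain $\Omega(t)\subset\mathbb R^2$ whose boundary moves with the fluid. With unit density and viscosity,
\begin{equation}\label{NS}
\begin{gathered}
\pa_tu+u\cdot\nabla u=\dive\mathbf T,\quad \dive u=0\quad\text{in }\Omega(t),\\
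\mathbf Tn=\sigma\,\pa_s\tau\quad\text{on }\pa\Omega(t).
\end{gathered}
\end{equation}
Here $\mathbf T=\nabla u+\nabla u^T-pI$ is the stress, $n$ the outer normal, $\tau$ the unit tangent, $s$ the arc length and $\sigma>0$ the surface tension. An initial velocity is \emph{compatible} if it is divergence-free and its tangential stress vanishes on the boundary.

\begin{theorem}[Formation of a cusp]\label{main}
For every $\sigma>0$ there are a simply connected $C^\infty$ domain $\Omega(0)$, a compatible velocity $u_0\in C^\infty(\overline{\Omega(0)})$ and a time $T<\infty$ such that the solution of \eqref{NS} has the following properties.
\begin{itemize}
\item[i)] It is smooth for $0<t<T$. The boundary converges as $t\uparrow T$, and $\pa\Omega(t)$ is a simple closed curve for every $t\in[0,T]$.
\item[ii)] The boundary $\pa\Omega(T)$ has an inward cusp at a point $(x_*,0)$. Its two branches satisfy
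\[
|y|=\Big(\frac{\sigma}{16}+o(1)\Big)(x-x_*)^2,\qquad x\downarrow x_*.
\]
\item[iii)] At the boundary particle that arrives at $(x_*,0)$, the curvature is asymptotic to $-C(T-t)^{-2}$ for some $C>0$, and the speed equals
\[
\frac\sigma\pi\log\frac1{T-t}+O(1).
\]
\end{itemize}
\end{theorem}

To our knowledge this is the first singularity of a plane, simply connected Navier--Stokes drop with surface tension that occurs without self-contact. The scaling $u\mapsto Lu(Lx,L^2t)$ multiplies $\sigma$ by $L$ and preserves the statement. It therefore suffices to treat one small value of $\sigma$.

The mechanism is as follows. The drop has a thin notch. At distance about $\theta^2/2$ from the tip its half-width is about $\delta\theta+b\theta^3+\dots$, and the tip radius is about $\delta^2$. The surrounding flow decreases $\delta$ at a finite rate. Capillarity pulls the tip back at speed $\frac\sigma\pi\log\frac1\delta$, and so reopens it at a rate proportional to $b\log\frac1\delta$. We tune one parameter so that $b$ and $\delta$ vanish together. Whether the two sides stay apart is then decided by a term of order $\theta^4$. This term is created by inertia, and it has the favourable sign.

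Section~\ref{sec2} transforms the problem onto a disc and defines the initial data. In Section~\ref{sec3} we derive estimates that hold for arbitrarily small $\delta$. Section~\ref{sec4} contains the shooting argument. The local theory is recalled in the Appendix.

\section{Transformation onto a fixed domain}\label{sec2}

\subsection{Conformal formulation}

We identify $\mathbb R^2$ with $\mathbb C$ and consider flows symmetric about the real axis. Let $f(\cdot,t)$ map the unit disc $\DD$ conformally onto $\Omega(t)$, with $f(0,t)=0$ and $f'(0,t)>0$. Its Taylor coefficients are real. On the circle $\TT$ we write $\zeta=e^{i\theta}$, and we set
\[
m=1-|\zeta|^2,\qquad \lambda=-\log\zeta,\qquad J=|f'|^2,\qquad e=f'/\bar f'.
\]
Let $U,P,F$ be the compositions of $u$, $p$ and $\pa_tu+u\cdot\nabla u$ with $f$. We write $\langle X,Y\rangle=\int_\DD X\bar Y$, $(X,Y)=\re\langle X,Y\rangle$ and $\|\cdot\|=\|\cdot\|_{L^2(\DD)}$.

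With $n=\zeta f'/|f'|$ and $\tau=in$, the weak form of \eqref{NS} reads
\begin{equation}\label{weak}
(JF,W)+4(\db U,\db W)-2(Pf',\pa W)+\sigma\int_\TT\tau\cdot W_\theta\,d\theta=0
\end{equation}
for all smooth $W$. The \emph{Piola transform} of $W$ is $\tilde W=\bar f'W$. It is divergence-free in $\DD$ exactly when $W\circ f^{-1}$ is divergence-free in $\Omega$. We then call $W$ \emph{admissible}. For such $W$ the pressure term in \eqref{weak} vanishes. The chain rule gives
\begin{equation}\label{N}
\bar f'F=\tilde U_t+\cN,\qquad
\cN=-\overline{f_t'}\,U+\bar e\,(U-f_t)\pa U+\overline{(U-f_t)}\,\db U.
\end{equation}
In terms of $\Theta=\pa U-\frac12Pf'$ and $g=JF$, equation \eqref{weak} and incompressibility become
\begin{equation}\label{Theta}
\begin{gathered}
4\db\Theta=g\ \text{ in }\DD,\qquad \pa_\theta\big(U-\tfrac\sigma2n\big)=i\zeta\Theta\ \text{ on }\TT,\\
2\pa U=\Theta-e\bar\Theta,\qquad Pf'=-\Theta-e\bar\Theta.
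\end{gathered}
\end{equation}

Let $\cS\varphi$ be the holomorphic function with real part $\varphi$ on $\TT$ that is real at $0$. The kinematic condition is $U=f_t+\beta f_\theta$ on $\TT$, where $\beta$ is real and odd in $\theta$. Equivalently,
\begin{equation}\label{kin}
f_t=\zeta f'\,\cS\big[\re(\bar\zeta U/f')\big].
\end{equation}
Put $G=\cS[\sigma/(2|f'|)]$ and $h=f_t+f_\lambda G$. On $\TT$ we have
\[
U-\tfrac\sigma2n=h+f'B,\qquad B=i\zeta(\beta+\im G)=\beta_1(1-\zeta^2)+\gamma-\zeta^2\bar\gamma,
\]
with $\beta_1\in\mathbb R$ and a holomorphic $\gamma=O(\zeta^3)$. We extend $B$ to $\DD$ in the manner of Ahlfors and Weill \cite{AW}:
\begin{equation}\label{B}
B=\beta_1(1-\zeta^2)+\gamma-\zeta^2\bar\gamma-\zeta m\overline{\gamma'}-\tfrac12m^2\overline{\gamma''},\qquad \db B=-\tfrac12m^2\overline{\gamma'''}.
\end{equation}
This field is tangent to $\TT$, and $B(1)=0$ by symmetry.

Let $\Pi$ be the Bergman projection. For holomorphic $\varphi$ let $T_{\bar\varphi}k=\Pi(\bar\varphi k)$, so that $T_{\bar\varphi}\Pi X=\Pi(\bar\varphi X)$. Define $\cJ1=0$ and $\cJ\zeta^j=\zeta^{j-1}/(j+1)$ for $j\ge1$. Then $\langle\cJ k,Q'\rangle=\langle k,Q\rangle$ if $Q(0)=0$.

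We describe the domain by
\[
M=\Pi J=T_{\bar f'}f',
\]
whose coefficients are the moments of the area in the variable $\zeta$. For Stokes flow their evolution is classical \cite{Ho,CHK}. The following lemma includes inertia.

\begin{lemma}\label{mom}
We have $T_{\bar f'}(\gamma/\zeta^2)'=\frac14\cJ\Pi\bar g$. The function $R=\Theta-h'-\pa(f'B)$ satisfies
\begin{equation}\label{R}
\db R=\tfrac14g-\pa(f'\db B),\qquad R|_\TT=0,
\end{equation}
and
\begin{equation}\label{M}
M_t+\zeta(T_{\bar G}M)'=\cT:=-\tfrac12T_{\bar f'}\cJ\Pi g-\Pi\big(2\re(\bar f'R)+\dive(JB)\big).
\end{equation}
If $f$ is a quadratic polynomial, $f^*(\zeta)=f(1/\zeta)$, and $H=O(\zeta^3)$ is holomorphic, then
\begin{equation}\label{direct}
\overline{\langle\cT,H\rangle}=\frac14\int_\DD g\Big((\bar f-f^*)H+\int_0^\zeta H\,df^*\Big)-\frac14\int_\DD\bar g\int_0^\zeta H\,df.
\end{equation}
Formula \eqref{direct} uses only \eqref{R}, the tangency of $B$, and $\db B|_\TT=0$.
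\end{lemma}

\begin{proof}
The function $\Xi=R+\pa(f'B)$ satisfies $4\db\Xi=g$, and $\Xi\,d\zeta=d(f'B)$ on $\TT$. This gives \eqref{R}. By Stokes' theorem, $\int Q'f'\db B=-\frac14\int gQ$ for holomorphic $Q$. Since $\Pi(\frac12m^2\gamma''')=(\gamma/\zeta^2)'$, the formula for $\gamma$ follows.

Multiplying $\Theta=h'+\Xi$ by $2\bar f'$ and taking real parts, we get
\[
-PJ=J_t-\dive(J\zeta G)+\dive(JB)+2\re(\bar f'R).
\]
Let $W=\int_0^\zeta H\,df$. Testing \eqref{weak} with $W$ and $iW$ gives
\[
\langle PJ,H\rangle=\tfrac12\langle g,W\rangle+\tfrac\sigma2\int_\TT|f'|\bar H\,d\theta.
\]
The last integral cancels the boundary flux of $J\zeta G$. This proves \eqref{M}.

Finally, $\overline{\langle\cT,H\rangle}=-\frac12\int\bar gW-\int(\bar f'\Xi+f'\bar\Xi)H$. We integrate by parts, using $\bar f'=\db\bar f$ and $f'H=\pa W$. Because $B$ is tangent, the result is
\[
\frac14\int(g\bar fH-\bar gW)+\frac1{2i}\oint f'B\,\bar f\,dH.
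\]
On $\TT$ we have $\bar f=f^*$. Hence the last term equals $-\frac14\int gQ$ with $Q=\int_0^\zeta f^*dH$, and \eqref{direct} follows.
\end{proof}

Conversely, any $g$ of mean zero determines $\gamma$ by the first formula of the lemma. It then determines $B[g]$ by \eqref{B} with $\beta_1=0$, and $R[g]$ by \eqref{R}. The latter problem is solvable because its right-hand side integrates to zero against all holomorphic functions. For general $g$ we first subtract a multiple of a fixed radial bump function near $0$.

\subsection{Function spaces}

The tip of the notch is $f(1)$. We define
\[
c=-f''(1),\qquad \delta=\frac{f'(1)}c,\qquad y(\theta)=\im f(e^{i\theta}),\qquad b=\frac{y'''(0)}6,
\]
and set $\rho=|1+\delta-\zeta|$ and $\ell=\log(1/\delta)$. All maps below satisfy $c\simeq1$ and $|f'|\simeq\rho$. Note that $m\lesssim\rho$.

Constants in $\lesssim$ are independent of $\delta$. We write $A\la A'$ if $A\le C\ell^CA'$ with such a constant $C$. A smooth function is a \emph{symbol of degree $a$} if $|\nabla^jX|\la\rho^{a-j}$ for each $j$.

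We use the three M\"obius fields $Z=q\pa+\bar q\db$ given by
\[
q_1=i\delta\zeta,\qquad q_2=\tfrac12(1-\zeta^2),\qquad q_3=\tfrac i2(1-\zeta)^2.
\]
They are tangent to $\TT$, and
\begin{equation}\label{span}
\sum|q_j|\simeq\rho,\qquad 1+\delta-\zeta=-iq_1+(1+\delta)(q_2-iq_3).
\end{equation}
Let $Z^\alpha$ denote a product of $|\alpha|$ such fields. Put
\begin{gather*}
\|X\|_n=\sum_{|\alpha|\le n}\|Z^\alpha X\|,\qquad \|X\|_{1,n}=\|X\|_n+\|\nabla X\|_n,\\
\|X\|_{\cX^n_a}=\|\rho^{-a-1}X\|_n,\qquad \|X\|_{\cA^n_a}=\|X\|_{\cX^n_a}+\|\nabla X\|_{\cX^n_{a-1}},\\
\|X\|_{\cK^n_a}=\sum_{j\le n}\|\rho^{j-a-1}\nabla^jX\|.
\end{gather*}
Thus the lower index is the degree at the tip, and $\cK^{n+1}_a\subset\cA^n_a\subset\cX^{n+1}_a$. By \eqref{span}, these three norms are equivalent on holomorphic functions. For holomorphic $k$ and $-1\le s\le n$ we also use
\[
\|k\|_{\cH^{s,n}}=\|\rho^{n-s}k^{(n)}\|+\sum_{j<n}|k^{(j)}(0)|.
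\]
Inclusions are always understood with bounds in the sense of $\la$.

\begin{lemma}\label{calc}
Let $n\ge1$ and let $a,a'$ be integers.
\begin{itemize}
\item[i)] $\|X/\rho\|\lesssim\ell\|X\|_{H^1}$. Hence $\|\cdot\|_{1,n}$ and $\|\cdot\|_{\cA^n_0}$ are equivalent up to a factor $\ell$.
\item[ii)] $|X|\lesssim\rho^a\|X\|_{\cA^1_a}$, and
\[
\cA^n_a\cX^n_{a'}\subset\cX^n_{a+a'},\qquad \cA^n_a\cA^n_{a'}\subset\cA^n_{a+a'},\qquad \cA^1_0\cA^0_0\subset\cA^0_0.
\]
If $a\ge0$, $\nabla X\in\cA^n_a$ and $X(1)=0$, then $X\in\cA^{n+1}_{a+1}$. The spaces $\cK^{n+1}$ obey the same rules as $\cA^n$.
\item[iii)] If $X|_\TT=0$, then $\|X\|_{\cA^n_{a+1}}\lesssim\|\db X\|_{\cX^n_a}$.
\end{itemize}
\end{lemma}

\begin{proof}
For i), use H\"older's inequality and $\|X\|_{L^p}\lesssim\sqrt p\,\|X\|_{H^1}$ with $p=\ell$.

For ii), cover $\overline\DD$ by patches of diameter comparable to $\rho$, on each of which one of the fields has size $\rho$. After rescaling and straightening, this field is $\pa_1$ on a unit square. There $H^1\subset L^2_1L^\infty_2$, and the $L^\infty_1L^2_2$ norm of $Y$ is controlled by the $L^2$ norms of $Y$ and $\pa_1Y$. Combining the two bounds controls $\|X\|_\infty$ by the $H^1$ norms of $X$ and $\pa_1X$. The product rules now follow from Leibniz' rule. The next claim follows by integrating the pointwise bound for $\nabla X$ from the point $1$. For $\cK^{n+1}$ one uses that $H^{n+1}$ of a square is an algebra.

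For iii), divide $X$ by $(1+\delta-\zeta)^{a+1}$ to reduce to $a=-1$. Each $Z^\alpha X$ vanishes on $\TT$, so
\[
\|Z^\alpha X/m\|\lesssim\|\nabla Z^\alpha X\|\simeq\|\db Z^\alpha X\|.
\]
Finally, $\db Z=(Z+\overline{q'})\db$.
\end{proof}

The differential operator $D_n$ with $D_n\zeta^j=\binom{j+n+1}{n}\zeta^j$ has order $n$ and polynomial coefficients. Every holomorphic $k$ has the representation $k=\Pi(m^nD_nk)$.

\begin{lemma}\label{hol}
Let $k$ and $\varphi$ be holomorphic.
\begin{itemize}
\item[i)] $\|\rho^am^{j+1}k'\|\lesssim\|\rho^am^j\re k\|$ for $j\geq0$ and all $a$. For $a\ge0$ we have $\|\rho^ak\|\lesssim\|\rho^amk'\|+|k(0)|$. In particular $\cH^{s,n}$ controls $\|\rho^{(j-s)_+}k^{(j)}\|$ for all $j\le n$.
\item[ii)] $\|\Pi X\|_{\cH^{s,n}}\la\|X\|_{\cX^n_{s-1}}$ for $-1\le s\le n$.
\item[iii)] $\|T_{\bar\varphi}k\|_{\cH^{s+a,n}}\lesssim\|\rho^{-a}\varphi\|_\infty\|k\|_{\cH^{s,n}}$ if $0\le s,\,s+a\le n$.
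\item[iv)] $\cS$ maps $\cA^n_a$ into $\cK^{n+1}_a$ for $a=-1,0$.
\item[v)] Admissible fields satisfy Korn's inequality $\|W\|_{H^1}\lesssim\|\db W\|+\|\tilde W\|$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The first bound is the interior estimate on discs of radius comparable to $m$. The second is Hardy's inequality along radii, on which $\rho$ is comparable to a nonincreasing function.

ii) Split $X$ into $O(\ell)$ pieces $X_r$ supported where $\rho\simeq r$, and let $k=\Pi X_r$. By M\"obius invariance $\Pi$ commutes with $Z+q'$. Hence \eqref{span} gives $\|\rho^nk^{(n)}\|\lesssim\|X_r\|_n$, which suffices where $\rho\simeq r$. Elsewhere the Bergman kernel gives $|k^{(n)}|\lesssim r(r+\rho)^{-n-2}\|X_r\|$, which suffices because $s\ge-1$. The derivatives at $0$ are bounded by $\|X\|_{L^1}$.

iii) Differentiate $T_{\bar\varphi}k=\Pi(\bar\varphi m^nD_nk)$ $n$ times. The resulting kernel is $O(m(\eta)^n|1-\zeta\bar\eta|^{-n-2})$. Moreover $\rho(\zeta)/\rho(\eta)\lesssim|1-\zeta\bar\eta|/m(\eta)$. Inserting the weight $\rho^{n-s-a}$ therefore leaves the kernel $m(\eta)^j|1-\zeta\bar\eta|^{-j-2}$ with $j=s+a\ge0$. This kernel is bounded on $L^2$ \cite{FR}.

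iv) We have $(\cS X)'=2\Pi\pa X$ for real $X$. Apply ii), i) and Lemma~\ref{calc}~i).

v) Write $W=W_0+k$ with $\|W_0\|_{H^1}\lesssim\|\db W\|$. Admissibility gives $\|\rho\re(k'/f')\|\lesssim\|\db W\|$. By i), $\|k'\|\lesssim\|\db W\|+|k'(0)|$. Interior estimates bound $|k(0)|+|k'(0)|$ by $\|\tilde W\|+\|W_0\|$.
\end{proof}

We record one more identity. Let $Y$ be smooth and supported in $|\lambda|\le1$, and let $k$ be holomorphic there. Integration by parts in the half-plane $\re\lambda>0$ gives
\begin{equation}\label{flat}
\int Yk\,dA_\lambda=\frac{(-2)^n}{n!}\int(\re\lambda)^n\,(\db_\lambda^nY)\,k\,dA_\lambda.
\end{equation}
We fix a smooth cutoff $\chi=\chi(|\lambda|)$, equal to $1$ for $|\lambda|\le\frac12$ and to $0$ for $|\lambda|\ge1$.

\subsection{The flow around a parabola}

Let $\Lambda=\lambda/\delta$, and let a star denote the substitution $\lambda\mapsto-\lambda$. Define
\[
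f_0=-\frac c2(\lambda+\delta)^2,\qquad G_0=\frac{\sigma}{\pi c\delta}\int_0^\infty\frac{ds}{\Lambda+\cosh s},\qquad h_0=f_{0,\lambda}G_0.
\]
Then $\re G_0>0$, and $\re G_0=\sigma/(2|f_0'|)$ on $\re\lambda=0$. For large $\Lambda$,
\[
h_0=-\tfrac\sigma\pi\log2\Lambda+O(|\Lambda|^{-1}\log|\Lambda|).
\]
Put
\[
U_0^{\rm rel}=\frac i{\bar f_0'}\,\db\im\big[(\bar f_0-f_0^*)h_0\big],\qquad P_0=-2\re\frac{h_0'}{f_0'},\qquad U_0=U_0^{\rm rel}+\frac\sigma\pi\ell.
\]
Differentiation shows that $\Theta=h_0'$ for this flow, and that on the boundary
\[
U_0^{\rm rel}=if_{0,\lambda}\im G_0=h_0+\tfrac\sigma2n_0.
\]
Thus $(f_0,U_0,P_0)$ solves \eqref{Theta} with $g=0$. The field $U_0^{\rm rel}$ is tangent to the parabola and vanishes at its tip. For large $\Lambda$,
\begin{equation}\label{Stokeslet}
U_0=-\frac\sigma\pi\log2|\lambda|+\frac\sigma{4\pi}\Big(\frac{\lambda^2}{\bar\lambda^2}-1\Big)+O\Big(\frac{\log|\Lambda|}{|\Lambda|}\Big).
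\end{equation}
These expansions may be differentiated. Near the tip, $U_0$ and $P_0$ are symbols of degrees $0$ and $-2$. The functions $\pa_\delta U_0$ and $\delta\pa_\delta^2U_0$ have degree $-1$, and $\pa_\delta P_0$ has degree $-3$.

The acceleration $F_0=(U_0^{\rm rel}\cdot\nabla_z)U_0$, where $z=f_0$, is too singular to be treated as an error. We compensate it by a correction of the shape. Let $\cE=2+\lambda\pa_\lambda+\bar\lambda\db_\lambda$. Then
\begin{equation}\label{Euler}
\cE^{-1}Y(\lambda)=\int_0^1Y(s\lambda)\,s\,ds,\qquad \int\lambda Y\,k_\lambda\,dA_\lambda=-\int(\cE Y)\,k\,dA_\lambda,
\end{equation}
where in the second formula $Y$ has compact support and $k$ is holomorphic. Guided by \eqref{direct}, we define $g_0=|f_{0,\lambda}|^2F_0$ and
\begin{equation}\label{X}
\begin{gathered}
4X_S=(\bar f_0-f_0^*)g_0-\lambda(f_0^*)_\lambda\,\cE^{-1}g_0+\lambda f_{0,\lambda}\,\cE^{-1}\bar g_0,\\
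X=-\lambda\,\cE^{-1}X_S/h_0.
\end{gathered}
\end{equation}
The correction $f^\sharp=f^\sharp(\delta,c)=\sum_{j\ge1}a_j\zeta^j$ is defined by $f^{\sharp\prime}=\Pi(\chi\bar X/\zeta)$. Thus, for holomorphic $k$,
\begin{equation}\label{sharp}
\overline{\langle f^{\sharp\prime},k\rangle}=\int\chi X\,\zeta k\,dA_\lambda,\qquad \pi a_j=\int\chi Xe^{-j\lambda}dA_\lambda.
\end{equation}
For $k=\sum k_j\zeta^j$ with real coefficients, write
\[
[k](\theta)=\sum k_j\big(\sin j\theta-j\theta+j^3\theta^3/6\big).
\]
In particular $y=c\delta\theta+b\theta^3+[f]$.

\begin{lemma}\label{corr}
For all $j\geq0$,
\[
|\nabla^jX|\lesssim\rho^{3-j},\qquad |\nabla^j\pa_\delta X|\lesssim\delta^{-1}\rho^{3-j}\log^{-2}(2+\rho/\delta).
\]
Moreover $\|f^{\sharp\prime}\|_{\cH^{4,n}}\la1$ for each $n\ge4$. With constants independent of $\sigma\le1$, we have $\|f^\sharp\|_{C^3}\lesssim\sigma$ and
\begin{equation}\label{width}
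[f^\sharp](\theta)=\frac{\sigma c^2}{64}\theta^4+O\big(\sigma\theta^5+\theta^4/\ell+\delta^{1/2}\theta^3\big),\qquad 0<\theta<1.
\end{equation}
\end{lemma}

\begin{proof}
By scaling, $X=\sigma c^2\delta^3\mathsf X(\Lambda)$ with a fixed smooth function $\mathsf X$. For large $\Lambda$, the functions $g_0$, $X_S$ and $\cE^{-1}X_S$ have differentiable expansions
\[
A_1\log|\Lambda|+A_2+O(|\Lambda|^{a-1/2}).
\]
Here $A_1,A_2$ are homogeneous of degree $a$, with $a=0,2,2$ respectively. Indeed, $\cE^{-1}$ preserves this form and divides $A_1$ by $a+2$. After division by $h_0$ we obtain
\[
\mathsf X=\mathsf X_\infty+O(|\Lambda|^3/\log|\Lambda|),\qquad (\cE-5)\mathsf X=O(|\Lambda|^3/\log^2|\Lambda|),
\]
where $\mathsf X_\infty$ is homogeneous of degree $3$. This gives the bounds on $X$. The bound in $\cH^{4,n}$ follows from Lemma~\ref{hol}~ii).

To find $\mathsf X_\infty$, take $c=1$ and write $\lambda=|\lambda|e^{i\phi}$ and $v=\frac\sigma\pi\log|\Lambda|$. To leading order $h_0=-v$. By \eqref{Stokeslet},
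\[
F_0=\frac{v\sigma}{4\pi}\Big(\frac1z+\frac z{\bar z^2}\Big),\qquad g_0=-\frac{v\sigma}{2\pi}\big(e^{-2i\phi}+e^{6i\phi}\big).
\]
Inserting this in \eqref{X} gives $4X_S=\frac{v\sigma}{2\pi}|\lambda|^2(e^{4i\phi}+e^{-4i\phi}-1-e^{8i\phi})$. Hence
\[
\mathsf X_\infty=\frac{|\Lambda|^3}{32\pi}\big(e^{5i\phi}+e^{-3i\phi}-e^{i\phi}-e^{9i\phi}\big).
\]
Uniformly for $|\phi|\le\pi/2$,
\[
\int_0^\infty\chi(s)s^4e^{-jse^{i\phi}}ds=24j^{-5}e^{-5i\phi}+O(j^{-7}).
\]
Only the term $e^{5i\phi}$ survives the angular integration. So $\mathsf X_\infty$ contributes $\frac{3\sigma c^2}{4\pi}j^{-5}+O(\sigma j^{-7})$ to $a_j$.

Formula \eqref{flat} with $n=6$ gives $|a_j|\lesssim\sigma j^{-5}$ for all $j$. For $j\le\delta^{-1/2}$, the contribution of $\mathsf X-\mathsf X_\infty$ is $O(j^{-5}/\ell)$. To see this, cut at $|\lambda|\simeq\delta^{3/4}$, estimate the inner part by its size, and apply \eqref{flat} to the outer part. Now \eqref{width} follows from
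\[
|\sin s-s+s^3/6|\lesssim\min(s^3,s^5),\qquad \Big[\sum j^{-5}\zeta^j\Big]=\frac{\pi\theta^4}{48}-\frac{\theta^5}{240}.\qedhere
\]
\end{proof}

\subsection{Initial data}

The reference shape is $p_*=\frac52\zeta-2\zeta^2+\frac12\zeta^3$. It has $p_*'=\frac12(1-\zeta)(5-3\zeta)$, so that $c=1$ and $\delta=b=0$. Its boundary is
\[
x=2\cos^3\theta-4\cos^2\theta+\cos\theta+2,\qquad y=2\sin\theta\,(1-\cos\theta)^2.
\]
The arc $0\le\theta\le\pi$ is simple. Indeed, $y$ increases where $\cos\theta\ge-\frac23$, and $x$ decreases where $\cos\theta\le0$. Moreover $x\ge1$ where $\cos\theta\ge0$, and $x<0$ where $\cos\theta\le-\frac23$.

For a small $\delta_0$ and $|b_0|\le2\delta_0^{2/5}$, we take
\[
f(\cdot,0)=p+f^\sharp(\delta_0,1).
\]
From now on $p$ denotes the real cubic polynomial with $p(0)=0$ for which this map has the parameters $(c,\delta,b)=(1,\delta_0,b_0)$. Then $\|p-p_*\|_{C^3}\le C\sigma+o(1)$ as $\delta_0\to0$. At later times we write
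\begin{equation}\label{dec}
f=p+f^\sharp(\delta,c)+r,\qquad M_r=T_{\bar f'}r'.
\end{equation}

\begin{lemma}[No self-contact]\label{emb}
There are $\varepsilon_0>0$ and $\sigma>0$ with the following properties. For small $\delta_0$ we have $\|f(\cdot,0)-p_*\|_{C^3}\le\varepsilon_0/2$. Suppose that $f$ has the form \eqref{dec}, with $\|f-p_*\|_{C^3}\le\varepsilon_0$, $0\le\delta\le\delta_0$ and $|b|\le3\delta^{2/5}$. If $\delta_0$ and $\|r\|_{H^5}$ are small enough, then $f$ is injective on $\overline\DD$. If $\delta>0$, then also $|f'|\simeq\rho$.
\end{lemma}

\begin{proof}
For small $\varepsilon_0$, the claim on $|f'|$ follows from the formula for $p_*'$. The upper arc remains simple: $\re f(e^{i\theta})$ increases near $\theta=0$, and the rest of the arc is a $C^1$ perturbation of a regular simple arc. By symmetry and the argument principle, it suffices to show that $y>0$ on $(0,\pi)$.

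The Cauchy--Schwarz inequality and $\sum j^9r_j^2\simeq\|r\|_{H^5}^2$ give
\begin{equation}\label{rem}
|[r](\theta)|\lesssim\|r\|_{H^5}\theta^4,\qquad [r](\theta)=o(\theta^4)\quad\text{as }\theta\to0.
\end{equation}
Since $[p_*]=\theta^5/2+O(\theta^7)$, there is an absolute $\theta_0$ such that $[p]$ dominates the term $O(\sigma\theta^5)$ of \eqref{width} on $(0,\theta_0)$ for small $\sigma$. On this interval we obtain
\[
y\ge c\delta\theta-C\delta^{2/5}\theta^3+\frac{\sigma c^2}{128}\theta^4.
\]
The right-hand side is positive for small $\delta$, because $\delta^{1/3}\theta^3\le\delta\theta+\theta^4$. On $[\theta_0,\pi)$, positivity follows from closeness to $p_*$. We choose first $\theta_0$, then $\varepsilon_0$, then $\sigma$.
\end{proof}

We fix these $\varepsilon_0$ and $\sigma$. All further constants may depend on them.

It remains to choose the velocity. In this paragraph $f=f(\cdot,0)=\sum f_j\zeta^j$. Let
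\[
w=-\zeta+\frac{f_1}{2f_2}\zeta^2,\qquad h=w+f_\lambda G,\qquad E=\int f\,dw^*,
\]
where $f_1,f_2$ are Taylor coefficients. Then $w$ has zero flux through $f(\TT)$, and $w'(1)$ is close to $-\frac94$. For $k$ holomorphic in $\lambda$, define the approximate reflection
\[
k^\circ=\overline{\sum_{j\le3}\frac{(-2\re\lambda)^j}{j!}\pa_\lambda^jk}.
\]
It satisfies $k^\circ=\bar k$ on $\TT$ and $\db_\lambda k^\circ=-\frac43(\re\lambda)^3\,\overline{\pa_\lambda^4k}$. For $|\zeta|\ge\frac14$ put
\[
\psi=\im\Big[\bar fh-f^\circ f_\lambda G-E^\circ-\int w^*df\Big],\qquad P=-2\re(h'/f').
\]
The function $\psi$ is single-valued because the flux vanishes, and we normalize it to be odd in $\theta$. We multiply $\psi$ and $P$ by a fixed radial cutoff that vanishes for $|\zeta|\le\frac14$ and equals $1$ for $|\zeta|\ge\frac12$. The initial velocity is $U=i\db\psi/\bar f'$.

\begin{lemma}\label{data}
This velocity is smooth and compatible, and depends smoothly on $b_0$. At $t=0$ we have $f_t=w$ and $\|U\|_{1,3}+\|\tilde U_t\|_3\la1$.
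\end{lemma}

\begin{proof}
By Lemmas~\ref{corr} and \ref{hol}~iv), the functions $\pa_\lambda^4f$ and $f_\lambda G$ are symbols of degree $0$. Differentiating $\psi$ shows that $U$ is a symbol of degree $0$. On $\TT$,
\[
U=w+if_\lambda\im G=h+\tfrac\sigma2n.
\]
For $|\zeta|\ge\frac12$,
\[
\Theta-h'=-\frac i{\bar f'}\im\pa\big(f_\lambda G\,\db f^\circ+\db E^\circ\big).
\]
This is a symbol of degree $1$ that vanishes on $\TT$. Hence the boundary condition in \eqref{Theta} holds, $f_t=w$, and $g=4\db\Theta$ has degree $0$.

By \eqref{weak} and \eqref{N}, $\tilde U_t$ is the $L^2$ projection of $g/f'-\cN$ onto divergence-free fields. This projection commutes with $Z+\overline{q'}$, by M\"obius invariance. The last bound follows.
\end{proof}

\section{Estimates independent of the tip radius}\label{sec3}

Let $T=T(b_0)$ be the supremum of the times up to which the solution exists and satisfies $|b|<3\delta^{2/5}$. This section proves the following result.

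\begin{theorem}[Uniform estimates]\label{est}
If $\delta_0$ is small enough, then for all $|b_0|\le2\delta_0^{2/5}$ and $0\le s\le t<T$,
\begin{gather*}
-3\le\dot\delta\le-1,\qquad \|f-p_*\|_{C^3}\le\varepsilon_0,\qquad \|r\|_{H^5}\lesssim\ell(0)^{-1/4},\\
\|f(t)-f(s)\|_{C^3}\le\delta(s)^{0.49},\qquad |f_t'(1,t)-f_t'(1,s)|\le\delta(s)^{0.1},\\
\big|U(1,t)-\tfrac\sigma\pi\ell\big|\le C(\delta_0),\qquad \|U\|_{H^2}\lesssim\delta^{-2}.
\end{gather*}
\end{theorem}

\subsection{Admissible test functions}

The velocities at times $t$ and $t'$ satisfy different divergence constraints, but their Piola transforms satisfy the same one. Thus $\tilde U(t')-\tilde U(t)$ and its limit $\tilde U_t$ are divergence-free. This is the test function of \cite{Hu}, applied to a solution and its time translate.

In our problem $\tilde U_t/\bar f'$ is too singular at the tip. We therefore subtract the same quantity for the parabola. Let $a=U(1)-U_0(1)$, and define $\psi_0$ by
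\[
\nabla^\perp\psi_0=\pa_\delta\big[\bar f_0'(U_0+a)\big],\qquad \psi_0(1)=0,
\]
where $a$ and $c$ are held fixed in the derivative. Put $\chi_1=\chi(\delta^{-2/5}|\lambda|)$ and
\begin{equation}\label{V}
\tilde V_0=\dot\delta\,\nabla^\perp(\chi_1\psi_0),\qquad \tilde V=\tilde U_t-\tilde V_0,\qquad V=\tilde V/\bar f'.
\end{equation}
Then $V$ is admissible.

The proof of Theorem~\ref{est} is a continuity argument. Let $\mm=\delta^{-1/1000}$. Fix $N_0\ge3$ such that the data of Lemma~\ref{data} satisfy $\|U\|_{1,3}\le\ell^{N_0-1}$. On an interval $[0,t_1]\subset[0,T)$ we assume
\begin{equation}\label{boot}
\begin{gathered}
-3\le\dot\delta\le-1,\qquad \|f-p_*\|_{C^3}\le\varepsilon_0,\qquad \|M_r\|_{H^5}\le1,\\
\|U\|_{1,3}\le\ell^{N_0},\qquad \|\tilde U_t\|_3^2+\int_0^t\|V\|_{1,3}^2\le\mm^2,
\end{gathered}
\end{equation}
and we improve each bound. They hold strictly at $t=0$. To be precise, the argument is started at the times $t_j\downarrow0$ of Proposition~\ref{local}, after which the solution is smooth, and then $j\to\infty$.

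Factors of $\mm$ are always written explicitly and are never absorbed in $\la$. Summation over the intervals on which $\delta$ halves gives, for every $C$ and small $\delta_0$,
\begin{equation}\label{int}
\int_s^{t_1}\ell^C\big(\|V\|_{1,3}+\delta^{-1/2}\big)dt\le\delta(s)^{0.49}.
\end{equation}

\subsection{Estimates at a fixed time}

From now on $f_1$ denotes the quadratic polynomial with $f_1'=c(1+\delta-\zeta)$ and $f_1(0)=0$.

\begin{lemma}\label{fixed}
Assume \eqref{boot}.
\begin{itemize}
\item[i)] $\|r\|_{H^5}\lesssim\|M_r\|_{H^5}$. The following inclusions hold with norms $\la1$:
\begin{gather*}
f'\in\cH^{4,5}\cap\cK^5_1,\qquad 1/f',\,G\in\cK^5_{-1},\qquad G-\chi G_0\in\cK^5_0,\\
f'-f_1',\ \chi(f'-f_0')\in\cK^5_2,\qquad U,\,f_t\in\cA^3_0,\qquad \cN\in\cX^3_{-1}.
\end{gather*}
Moreover $|\beta|\la1/\rho$ and $|\beta_1|\la1$.
\item[ii)] Let $g\in\cX^n_d$ be symmetric, with $(d,n)=(0,3)$, or $n=4$ and $d\in\{0,1,2\}$. Then, with norms $\la\|g\|_{\cX^n_d}$,
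\begin{gather*}
\cJ\Pi g\in\cH^{d+2,n+1},\qquad \db B[g]\in\cK^{n+1}_d,\qquad R[g]\in\cA^n_{d+1},\\
B[g]\in\cK^{n+2}_1,\qquad \rho^{(j-d-2)_+}\nabla^jB[g]\in L^2\quad(j\le n+2).
\end{gather*}
\item[iii)] With norms $\la\mm$,
\[
f_t'\in\cH^{2,4},\qquad \nabla(U-\chi U_0)\in\cA^3_0,\qquad P-\chi P_0\in\cA^3_{-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
i) Lemma~\ref{hol}~iii) applied to $r'=T_{1/\bar f'}M_r$ gives $\|r'\|_{\cH^{4,5}}\lesssim\|M_r\|_{H^5}$. Together with Lemma~\ref{corr}, this bounds $f'$ in $\cH^{4,5}$. Hence $f'''\in\cK^3_0$ and $f''''\in\cK^2_0$. Lemma~\ref{calc}~ii) then gives the claims on $f'$ and on its differences with the two models. For $1/f'$ we use the algebra $H^5$ on each rescaled patch.

Lemma~\ref{hol}~iv) bounds $G$ in $\cK^5_{-1}$, and bounds $G-\cS[\chi\sigma/(2|f_0'|)]$ in $\cK^5_0$. The function $\cS[\chi\sigma/(2|f_0'|)]-G_0$ has zero real part on an arc around $1$, and is $O(\ell)$ at a fixed distance from $1$. By reflection, all its derivatives are $O(\ell)$ near $1$. The remaining claims follow from \eqref{kin} and \eqref{N}.

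ii) Lemma~\ref{hol} gives, successively,
\[
\Pi\bar g\in\cH^{d+1,n},\qquad \cJ\Pi\bar g\in\cH^{d+2,n+1},\qquad \gamma\in\cH^{d+2,n+2}.
\]
The same bound holds for $\cJ\Pi g$. In \eqref{B}, each factor $m$ compensates one derivative by Lemma~\ref{hol}~i). This gives the bounds on $B$ and $\db B$, where we also use $B(1)=0$ and Lemma~\ref{calc}. The bound on $R$ follows from \eqref{R} and Lemma~\ref{calc}~iii).

iii) By \eqref{N} and \eqref{boot}, $g=JF$ has norm $\la\mm$ in $\cX^3_0$. By ii), the functions $\bar f'R$ and $\dive(JB)$ lie in $\cX^4_2$. Hence $\cT\in\cH^{3,4}$. Also $M\in H^5$ and $|G|\la1/\rho$, so $T_{\bar G}M\in\cH^{4,5}$. Equation \eqref{M} now gives $\|M_t\|_{\cH^{3,4}}\la\mm$. Since
\[
f_t'=T_{1/\bar f'}\big(M_t-T_{\bar f_t'}f'\big),
\]
we obtain
\[
\|f_t'\|_{\cH^{2,4}}\la\mm+\|f_t'\|_\infty\lesssim\mm+\|f_t'\|^{1/2}\|f_t'\|_{H^2}^{1/2}.
\]
The last term is absorbed, because $\|f_t'\|\la1$.

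Next, $\Theta=f_t'+(f_\lambda G)'+\pa(f'B)+R$ and $f_\lambda G-\chi h_0\in\cK^5_1$. Hence $\Theta-\chi h_0'\in\cA^3_0$. The algebraic relations in \eqref{Theta} give the claims on $P$ and on $\pa(U-\chi U_0)$.

Finally let $S=\db(U-\chi U_0)$. Then $\pa S\in\cX^3_{-1}$. The boundary condition in \eqref{Theta} says that
\[
\db U=\zeta^2(\pa U-\Theta)+\tfrac{i\sigma}2\zeta n_\theta\quad\text{on }\TT,
\]
and the model satisfies the same relation. Since $n-\chi n_0\in\cK^5_1$, the function $S$ has the same trace as an element of $\cA^3_0$. Apply Lemma~\ref{calc}~iii) to the conjugate of their difference.
\end{proof}

We have $U(1)=f_t(1)$ and $f_t'(1)=c\dot\delta+\dot c\delta$. Lemma~\ref{fixed} therefore implies $\|f_t\|_{C^2}+|\dot c|\la\mm$. It also implies that
\begin{equation}\label{close}
U-\chi U_0-a,\qquad U-f_t-\chi U_0^{\rm rel},\qquad f_t'-\dot\delta\chi\pa_\delta f_0'
\end{equation}
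have norms $\la\mm$ in $\cA^3_1$.

\begin{lemma}\label{timeder}
Under \eqref{boot},
\begin{gather}
U_t=V+\dot\delta\chi\,\pa_\delta U_0+E_1,\qquad \|E_1\|_{\cA^3_0}\la\delta^{-0.41},\label{Ut}\\
\|U_t\|_{\cA^3_0}+\|f_{tt}\|_{\cA^3_0}\la\delta^{-1}+\|V\|_{1,3},\qquad
\delta|\ddot\delta|\la\delta^{-0.41}+\|V\|_{1,3}.\label{ftt}
\end{gather}
\end{lemma}

\begin{proof}
We have $U_t=V+(\tilde V_0-\overline{f_t'}U)/\bar f'$. Insert \eqref{V} and \eqref{close}. Where $\chi_1=1$, the terms $\dot\delta\,\overline{\pa_\delta f_0'}(U_0+a)$ cancel. What remains, besides $V+\dot\delta\chi\pa_\delta U_0$, is of two kinds. There are terms of norm $\la\mm^2$ in $\cA^3_0$. There are also terms of degree $-1$ supported in $\rho\gtrsim\delta^{2/5}$, whose norm in $\cA^3_0$ is $\la\mm^2\delta^{-2/5}$. This proves \eqref{Ut} and the bound on $U_t$.

Differentiating the kinematic condition gives
\[
f_{tt}=\zeta f'\,\cS[\re(\bar\zeta Y/f')],\qquad Y=U_t+(U-f_t)\overline{f_t'/f'}.
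\]
Put
\[
\nu=-\frac{\sigma\dot\delta}{\pi\delta},\qquad Y_0=\pa_\delta U_0^{\rm rel}+U_0^{\rm rel}\,\overline{\pa_\delta f_0'/f_0'}.
\]
Then $\delta Y_0$ is a symbol of degree $0$. By \eqref{Ut} and \eqref{close},
\[
Y=\nu\chi+\dot\delta\chi Y_0+Y_1,\qquad \|Y_1\|_{\cA^3_0}\la\delta^{-0.41}+\|V\|_{1,3}.
\]
The field $U_0^{\rm rel}$ is tangent to the parabola for every $\delta$. Hence $\re(\bar\zeta Y_0/f_0')=0$ on $\TT$. The datum contributed by $Y_0$ may thus be replaced by $\dot\delta\chi\re\big(\bar\zeta Y_0(1/f'-1/f_0')\big)$, whose norm in $\cA^3_0$ is $\la\delta^{-1}$. The same bound holds for the datum of $\nu(1-\chi)$. The constant $\nu$ contributes $\nu-\nu(1-\zeta^2)f'/f'(0)$ to $f_{tt}$.

Lemma~\ref{hol}~iv) now gives $f_{tt}=\nu+k_0+k_1$ with
\[
\|k_0\|_{\cK^4_0}\la\delta^{-0.41}+\|V\|_{1,3},\qquad \|k_1\|_{\cK^4_1}\la\delta^{-1}.
\]
Since $|\ddot\delta|\la|f_{tt}'(1)|+\delta|f_{tt}''(1)|+\mm^2$, the bounds \eqref{ftt} follow.
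\end{proof}

\subsection{Subtraction of the weak formulations}

Differentiate \eqref{weak} in time with $W$ fixed, and then take $W$ admissible. The term containing $P_t$ vanishes. We obtain
\begin{multline}\label{diff}
(\tilde V_t+\pa_t\tilde V_0+\cN_t,\tilde W)+(f_t'\bar f'F,W)\\
+4(\db U_t,\db W)-2(Pf_t',\pa W)+\sigma\int_\TT\tau_t\cdot W_\theta\,d\theta=0.
\end{multline}
The flow around the parabola satisfies \eqref{weak} with $F=0$ and test function $\chi W$. We differentiate this identity in $\delta$, multiply by $\dot\delta$, and subtract it from \eqref{diff}. We claim that the result has the form
\begin{equation}\label{lin}
(\tilde V_t,\tilde W)+4(\db V,\db W)=(\cF_0,\tilde W)+(\cF_1,\nabla W)+(\cF_2,W/\rho),
\end{equation}
where
\begin{equation}\label{rhs}
\|\cF_0\|_3\la\delta^{-1}+\|V\|_{1,3},\qquad \|\cF_1\|_3+\|\cF_2\|_3\la\delta^{-0.41}+\delta^{1/5}\|V\|_{1,3}.
\end{equation}
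Terms containing derivatives of $\chi$ have smooth coefficients of size $\la1$ and satisfy these bounds. We check the others.

\medskip\noindent{\bf Viscous term.} By \eqref{Ut}, the difference is $4(\db V+\db E_1,\db W)$. The part with $E_1$ goes into $\cF_1$.

\medskip\noindent{\bf Pressure term.} Admissibility gives $(\chi\,\pa_\delta P_0\,f',\pa W)=0$. Hence $\pa W$ is paired with a multiple of
\[
Pf_t'-\dot\delta\chi P_0\,\pa_\delta f_0'+\dot\delta\chi\,\pa_\delta P_0\,(f'-f_0').
\]
By Lemma~\ref{fixed} and \eqref{close}, this has norm $\la\mm^2$ in $\cX^3_{-1}$.

\medskip\noindent{\bf Boundary term.} We have $\tau_t=i\tau\im(f_t'/f')$. Therefore $\tau_t-\dot\delta\chi\pa_\delta\tau_0$ has norm $\la\mm$ in $\cA^3_0$. Stokes' theorem turns its pairing with $W_\theta$ into a pairing of its gradient with $\nabla W$.

\medskip\noindent{\bf Convective terms.} Apart from the term containing $e_t$, each term of $\cN_t$ is bilinear. One factor is $U_t$ or $f_{tt}$, the other is $U$ or $f_t$, and one of the two carries a spatial derivative. By Lemma~\ref{calc}~ii), Lemma~\ref{fixed}~i) and \eqref{ftt}, these terms satisfy the bound for $\cF_0$. No factor $\mm$ occurs here. The term with $e_t$ and the term $(f_t'\bar f'F,W)$ contribute at most $\mm^2$, up to logarithms, to $\cF_2$.

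\medskip\noindent{\bf Time derivative of the correction.} The field $\pa_t\tilde V_0$ is supported in $\rho\lesssim\delta^{2/5}$. It is a symbol of degree $0$ with amplitude $|\ddot\delta|+\delta^{-1}+|\dot a|+|\dot c|$. By \eqref{Ut}, $\dot a=V(1)+E_1(1)$. Hence \eqref{ftt} gives
\[
\|\rho^2\pa_t\tilde V_0\|_3\la\delta^{1/5}\big(\delta^{-0.41}+\|V\|_{1,3}\big).
\]
This goes into $\cF_2$, and \eqref{rhs} is proved.

\subsection{Estimate of the velocity}

\begin{lemma}\label{vel}
Under \eqref{boot}, $\|\tilde V(t)\|_3^2+\int_0^t\|V\|_{1,3}^2\la1$.
\end{lemma}

\begin{proof}
The operator $\cL=Z+\overline{q'}$ generates the Piola transformations of the M\"obius flow of $Z$. It preserves divergence-free fields and is skew-adjoint in $L^2$. Moreover,
\[
\cL\tilde W=\bar f'(Z+\bar\mu)W,\qquad \mu=q'+qf''/f'\in\cK^4_0.
\]
For $|\alpha|=j\le3$ let $\tilde V_\alpha=\cL^\alpha\tilde V$. We test \eqref{lin} with $\tilde W=(\cL^\alpha)^*\tilde V_\alpha$. Then
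\[
W=(-1)^jZ^{\alpha'}V_\alpha+\sum_{|\kappa|<j}Z^\kappa(c_\kappa V_\alpha),\qquad
V_\alpha=Z^\alpha V+\sum_{|\kappa|<j}c'_\kappa Z^\kappa V.
\]
Here $\alpha'$ is $\alpha$ in reverse order. The coefficients are polynomials in $Z^\kappa\bar\mu$ with $|\kappa|\le2$. By Lemma~\ref{calc}, they multiply $H^1$ into itself with norm $\la1$.

Put $A_j=\sum_{|\alpha|=j}\|\tilde V_\alpha\|^2$ and $I_j^2=\sum_{|\alpha|=j}\|V_\alpha\|_{H^1}^2$. Conformal invariance gives
\[
(\db ZV,\db W)+(\db V,\db ZW)=0.
\]
So the viscous term equals $4\|\db V_\alpha\|^2$, up to an error $\la I_j\sum_{i<j}I_i$. On the right-hand side of \eqref{lin} we integrate the tangent fields by parts. The time dependence of $q_1$ contributes a term of favourable sign, because $\dot\delta<0$. Korn's inequality, Lemma~\ref{hol}~v), yields for some fixed $N_1$
\begin{align*}
\dot A_j+C^{-1}I_j^2\le{}& CA_j+\ell^{N_1}I_j\sum_{i<j}I_i\\
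&+C\|\cF_0\|_3A_j^{1/2}+\ell^C\big(\|\cF_1\|_3+\|\cF_2\|_3\big)I_j.
\end{align*}
Multiply by the nonincreasing weights $\omega_j=\ell^{-(2N_1+1)j}$. Set $A=1+\sum\omega_jA_j$ and $I^2=\sum\omega_jI_j^2$. The commutator terms are at most $C\ell^{-1/2}I^2$ and can be absorbed. Since $\|V\|_{1,3}\la I$, the bounds \eqref{rhs} and Young's inequality give
\[
\dot A+C^{-1}I^2\le\ell^C\big(\delta^{-1}A^{1/2}+A+\delta^{-0.82}\big).
\]
We have $A(0)\la1$ by Lemma~\ref{data}. Since $\dot\delta\le-1$, we also have $\int_0^t\ell^C\delta^{-1}\le\ell(t)^{C+1}$. Gronwall's lemma applied to $A^{1/2}$ gives $A\la1$. Integrating the inequality then gives $\int_0^tI^2\la1$.
\end{proof}

\subsection{Estimate of the geometry}

\begin{lemma}\label{geo}
Under \eqref{boot}, $\|M_r\|_{H^5}^2\lesssim\ell(0)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\phi=D_{10}M_r$, so that $M_r=\Pi(m^{10}\phi)$. Put
\[
\mathsf n=\|m^5\phi\|\simeq\|M_r\|_{H^5},\qquad \mathsf d=\|m^5\phi/\rho\|.
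\]
We call a term \emph{negligible} if it is
\[
\la\delta^{-0.41}\mathsf d+\big(\delta^{-0.41}+\|V\|_{1,3}\big)\mathsf n.
\]
The identity $\langle k,\phi\rangle=\langle D_5k,m^5\phi\rangle$ gives
\begin{equation}\label{pair}
|\langle k,\phi\rangle|\lesssim\min\big(\|k\|_{\cH^{4,5}}\mathsf d,\ \|k\|_{H^5}\mathsf n\big).
\end{equation}
In particular, by Lemma~\ref{hol}~ii), the pairing of $\phi$ with a symbol of degree $3$ is negligible.

We insert $M=T_{\bar f'}p'+T_{\bar f'}f^{\sharp\prime}+M_r$ into \eqref{M} and pair with $\phi$. The polynomial $T_{\bar f'}p'$ produces only negligible terms. Up to these,
\begin{equation}\label{Mr}
\tfrac12\tfrac d{dt}\mathsf n^2+(M_r,\zeta G\phi')=(\cT,\phi)-(f^{\sharp\prime},\zeta f'G\phi')-\big(\pa_t(T_{\bar f'}f^{\sharp\prime}),\phi\big).
\end{equation}

\medskip\noindent{\bf I) Capillary dissipation.} Integration by parts gives
\[
(M_r,\zeta G\phi')=-\tfrac12\int|\phi|^2\dive(m^{10}\zeta G).
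\]
Harnack's inequality $m|G'|\le2\re G$ implies
\[
\dive(m^{10}\zeta G)\le m^9\re G\,\big(2m+4|\zeta|-20|\zeta|^2\big).
\]
The bracket is at most $-1$ for $|\zeta|\ge\frac12$. Since $1/|f'|$ is subharmonic, $\re G\ge\sigma/(2|f'|)$. Therefore
\[
(M_r,\zeta G\phi')\ge C^{-1}\mathsf d^2-C\ell\,\mathsf n^2.
\]

\medskip\noindent{\bf II) Dependence of $\cT$ on the domain.} Let $\hat g_0=\chi|f_0'|^2F_0$. By \eqref{Ut}, \eqref{close} and Lemma~\ref{fixed}~iii),
\[
g=\hat g_0+g_1+g_2,\qquad \|g_1\|_{\cX^4_1}\la\delta^{-0.41},\qquad g_2=JV,\qquad \|g_2\|_{\cX^4_2}\la\|V\|_{1,3}.
\]
We split $B$ and $R$ accordingly, and assign $\beta_1(1-\zeta^2)$ to the first part. Let $\varphi=f'-f_1'\in\cK^5_2$ and $K=J-|f_1'|^2\in\cK^5_3$. The pair $(B,R)$ satisfies \eqref{R} for the polynomial $f_1$, with $g$ replaced by $g'=g-4\pa(\varphi\db B)$. Denote the corresponding expression in \eqref{M} by $\cT_1[g']$. Then
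\[
\cT=\cT_1[g']-\tfrac12T_{\bar\varphi}\cJ\Pi g-\tfrac12T_{\bar f_1'}\cJ\Pi(g-g')-2\Pi\re(\bar\varphi R)-\Pi\dive(KB).
\]
By Lemmas~\ref{hol} and \ref{fixed}~ii), the three middle terms lie in $\cH^{4,5}$ for the part $\hat g_0+g_1$, and in $H^5$ for the part $g_2$. By \eqref{pair} they are negligible. The last term is treated in III).

The first three Taylor coefficients of $\phi$ contribute only negligible terms. For the rest of $\phi$, formula \eqref{direct} shows that $\cT_1[g']$ depends only on $g'$, and linearly. The function $g'-\hat g_0$ is the sum of a term in $\cX^4_1$ and a term in $\cX^4_2$, with the same bounds as $g_1$ and $g_2$.

For $d=1,2$ the operator $\cT_1$ maps $\cX^4_d$ into $\cH^{d+3,5}$. For the first two terms of \eqref{M} this follows as above from Lemma~\ref{fixed}~ii), applied to $f_1$. For the third term, the same lemma gives $\rho^{2-d}\nabla^6(|f_1'|^2B)\in L^2$. We then use that $\Pi$ commutes with $\pa_\theta$, together with Lemma~\ref{hol}~ii) for $n=0$. Hence only $\cT_1[\hat g_0]$ remains.

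In \eqref{direct} we remove the primitives by \eqref{Euler}, and then replace $f_1$ by $f_0$. This replacement changes the coefficient of $\phi$ by a symbol of degree $3$. Terms with a derivative of $\chi$ are negligible by \eqref{flat}. By \eqref{X}, we obtain, up to negligible terms,
\begin{equation}\label{lead}
\overline{\langle\cT_1[\hat g_0],\phi\rangle}=\int\chi X_S\,\phi\,dA_\lambda.
\end{equation}

\medskip\noindent{\bf III) Transport term.} Let $\mathsf D=1-i\pa_\theta$, and write $\phi=\mathsf D^5\psi$ with $\psi$ holomorphic. Then $\|\psi\|\simeq\mathsf n$. The function $Y=\mathsf D^5K$ satisfies $\|Y\|\la1$, and
\[
\mathsf D^5\dive(KB)=B\cdot\nabla Y+Y'.
\]
Here $Y'$ consists of products $\nabla^iB\,\nabla^jK$ with $i+j\le6$ and $j\le5$. For the part of $B$ due to $\hat g_0+g_1$, the bound in $\cK^6_1$ gives $\|\rho Y'\|\la\delta^{-0.41}$. For the part due to $g_2$, we have $B\in H^4$, $\rho\nabla^5B\in L^2$ and $\rho^2\nabla^6B\in L^2$. This gives $\|Y'\|\la\|V\|_{1,3}$. So $\langle Y',\psi\rangle=\langle\mathsf D^{-5}\Pi Y',\phi\rangle$ is negligible, by Lemma~\ref{hol}~ii) and \eqref{pair}.

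The orthogonal complement of the holomorphic functions is $\pa H^1_0$. Thus $Y=\Pi Y+\pa\xi$ with $\|\xi\|_{H^1_0}\la1$. Comparing the multipliers $\mathsf D^{10}$ and $D_{10}$, and using $T_{\bar f'}f^{\sharp\prime}\in\cH^{5,6}$, we get
\[
\Pi Y=10!\,\psi+k,\qquad \|\rho k'\|\la1.
\]
The field $B$ is tangent to $\TT$ and satisfies $|B|\le\rho\|\nabla B\|_\infty$. We use
\begin{gather*}
(B\cdot\nabla\psi,\psi)=-\tfrac12\int\dive B\,|\psi|^2,\\
(B\cdot\nabla\pa\xi,\psi)=-(\pa\xi,\psi\dive B)+(\xi/m,\ m\psi'\,\db B),
\end{gather*}
together with Hardy's inequality and $\mathsf n\lesssim1$. It follows that $|(B\cdot\nabla Y,\psi)|\la\|\nabla B\|_\infty\mathsf n$, which is negligible.

\medskip\noindent{\bf IV) Cancellation by the correction.} By \eqref{sharp},
\[
\overline{\langle f^{\sharp\prime},\zeta f'G\phi'\rangle}=\int\chi X\,f_\lambda G\,\phi_\lambda\,dA_\lambda.
\]
On the support of $\chi$, the difference $f_\lambda G-h_0$ is holomorphic and $\la\rho$. By \eqref{flat} with $n=6$, its contribution is $\la\int m^6\rho^{-2}|\phi'|\la\mathsf d$. By \eqref{X} and \eqref{Euler}, the contribution of $h_0$ equals the right-hand side of \eqref{lead}, up to a negligible term. These two terms cancel in \eqref{Mr}.

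\medskip\noindent{\bf V) Time derivative of the correction.} The terms containing $f_t'$ or $\dot c$ are negligible by \eqref{sharp} and \eqref{flat}. For the term containing $\dot\delta$, the same formulas and Lemma~\ref{corr} give the bound
\[
\frac C\delta\int\frac{m^5|\phi|}{\rho\log^2(2+\rho/\delta)}\le C\delta^{-2/5}\mathsf d+C\delta^{-1}\ell^{-3/2}\mathsf n.
\]
Here we have split the integral at $\rho=\delta^{3/5}$ and used the Cauchy--Schwarz inequality.

\medskip
We collect I)--V), absorb $\mathsf d$, and use $\mathsf n\lesssim1$. This gives
\[
\frac d{dt}\mathsf n^2\le\ell^C\big(\delta^{-0.82}+\|V\|_{1,3}\big)+C\delta^{-1}\ell^{-3/2}.
\]
Since $\mathsf n(0)=0$ and $\dot\delta\le-1$, the lemma follows from \eqref{int}.
\end{proof}

\subsection{Final estimate}

\begin{proof}[Proof of Theorem~\ref{est}]
Lemma~\ref{geo} improves the bound on $M_r$ in \eqref{boot} and gives the claim on $r$. Lemma~\ref{vel} and $\|\tilde V_0\|_3\la1$ improve the last bound in \eqref{boot}.

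We have $\|\chi\pa_\delta U_0\|_{1,3}\lesssim\ell/\delta$. Integrating \eqref{Ut} and using \eqref{int}, we get
\[
\|U(t)\|_{1,3}\le\|U(0)\|_{1,3}+C\ell^2.
\]
This improves the bound on $U$. Also $\dot a=V(1)+E_1(1)$ is integrable, which gives the claim on $U(1,t)$. The bound in $H^2$ follows from Lemma~\ref{fixed}~iii).

Now let $s<t$ with $\delta(t)\ge\delta(s)/2$, so that $t-s\lesssim\delta$. Agmon's inequality, $\|f_t\|_{H^3}\la\mm$ and $\|f\|_{H^5}\la1$ give
\[
\|f(t)-f(s)\|_{C^3}\la(\mm\delta)^{1/2}.
\]
To control $\dot\delta$, take imaginary parts in $U=f_t+\beta f_\theta$. We have $|\beta|\la1/\rho$ and $|y_\theta|\la\delta+|b|\theta^2+\theta^3$. At $\theta=\delta(s)^{1/3}$ this yields
\[
\Big|\frac{\im U(e^{i\theta})}\theta-f_t'(1)\Big|\la\mm\theta+\frac\delta{\theta^2}+|b|\la\delta^{0.33}.
\]
At this point \eqref{Ut} gives $|U_t|\la\|V\|_{1,3}+\delta^{-0.41}$. By \eqref{int}, $U(e^{i\theta})$ changes by at most $\delta(s)^{0.49}$ between $s$ and $t$. Consequently
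\[
|f_t'(1,t)-f_t'(1,s)|\lesssim\delta(s)^{0.15}.
\]
Summation over the intervals on which $\delta$ halves proves both continuity estimates of the theorem.

The first of these improves the bound on $f-p_*$. For the second, recall that $c\dot\delta=f_t'(1)-\dot c\delta$, that $c(0)=1$, and that $f_t'(1,0)=w'(1)$ is close to $-\frac94$. Hence $-3<\dot\delta<-1$. All bounds in \eqref{boot} are now strict for small $\delta_0$, so they hold on $[0,T)$.
\end{proof}

\section{Shooting procedure with respect to the geometry}\label{sec4}

We now prove Theorem~\ref{main}. Fix $\delta_0$ so small that Theorem~\ref{est} and Lemma~\ref{emb} apply. Then $T(b_0)\le\delta_0$, and $f(t)$ converges in $C^3$ as $t\uparrow T(b_0)$. By Lemma~\ref{emb}, the map $f(t)$ is injective on $\overline\DD$ for all $t\le T(b_0)$.

If $\delta$ has a positive limit, then the limiting boundary is a regular simple curve and $\|U\|_{H^2}$ stays bounded. Proposition~\ref{local} then continues the solution. Therefore, at $T(b_0)$, either $\delta\to0$ or $|b|=3\delta^{2/5}>0$.

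Let $\mathcal I=[-2\delta_0^{2/5},2\delta_0^{2/5}]$ and
\[
\mathcal I_\pm=\big\{b_0\in\mathcal I:\ \pm b(t)>\delta(t)^{2/5}\ \text{for some }t<T(b_0)\big\}.
\]
Both sets are relatively open, by continuous dependence on the data. Each contains an endpoint of $\mathcal I$.

They are also disjoint. Indeed, Theorem~\ref{est} gives $|b(t)-b(s)|\lesssim\delta(s)^{0.49}$ for $t\ge s$. So once $|b(s)|>\delta(s)^{2/5}$, the sign of $b$ cannot change. Since $\mathcal I$ is connected, some $b_0$ belongs to neither set. For this value $|b|\le\delta^{2/5}$ on $[0,T)$. Consequently $\delta(t)\to0$ and $b(t)\to0$ as $t\uparrow T$. This proves i).

At time $T$, formulas \eqref{dec}, \eqref{width} and \eqref{rem} give
\[
y(\theta)=\Big(\frac{\sigma c^2}{64}+o(1)\Big)\theta^4\quad(\theta\downarrow0),\qquad \re f(e^{i\theta})=x_*+\frac c2\theta^2+O(\theta^3).
\]
Eliminating $\theta$ and using the symmetry, we obtain ii).

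By Theorem~\ref{est}, $\dot\delta$ has a negative limit $-\kappa$. Hence $\delta\sim\kappa(T-t)$. The tip $f(1,t)$ is a material point by symmetry. The curvature there is
\[
\frac1{f'(1)}\Big(1+\frac{f''(1)}{f'(1)}\Big)=-\frac{1-\delta}{c\,\delta^2},
\]
and the velocity is $\frac\sigma\pi\log\frac1\delta+O(1)$. This proves iii) and completes the proof of Theorem~\ref{main}.\hfill$\square$

\subsection*{Concluding remarks}

For density $\varrho$ and viscosity $\mu$, the cusp is $|y|\sim\frac{\varrho\sigma}{16\mu^2}(x-x_*)^2$, and the tip speed is asymptotic to $\frac\sigma{\pi\mu}\log\frac1{T-t}$. The coefficient of the cusp vanishes with the density, so this shape is invisible in the Stokes approximation.

Extending the solution independently of a third variable gives a singular solution of the three-dimensional problem for a periodic liquid column. We make no claim for bounded three-dimensional drops.

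Our data are symmetric and are selected by one scalar condition. We expect the singularity to have codimension one, and to separate drops that splash from drops whose tip retreats. We have not proved this.

\appendix
\section{Local existence and regularity}

\begin{proposition}\label{local}
Let $\Omega(0)$ be a bounded, simply connected $C^\infty$ domain, and let $u_0$ be smooth and compatible. Let $q=7/2$.
\begin{itemize}
\item[a)] Problem \eqref{NS} has a unique solution on some interval $[0,t_0]$ with Lagrangian velocity in $W^{2,1}_q$. The time $t_0$ is bounded below if $u_0$ is bounded in $H^2\subset W_q^{2-2/q}$ and the boundary ranges over a compact set of regular simple $C^3$ curves.
\item[b)] The solution is smooth for $t>0$ and depends continuously on smooth families of data.
\item[c)] The map $f$ and the trace of $U$ are continuous at $t=0$ with values in $C^\infty$. Along a sequence $t_j\downarrow0$, the functions $U$, $\nabla U$, $U_t$ and all their derivatives $Z^\alpha$ converge in $L^2$ to the values determined by the data.
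\end{itemize}
\end{proposition}

Part a) is the known local existence theorem, see \cite{SS,Sh} and also \cite{So}. It is proved by the contraction principle, using maximal regularity for the linearized problem. Parts b) and c) are standard consequences of this construction by the parameter method \cite{An}. We recall the argument.

Let $v$ be the Lagrangian velocity, and let $v_1$ be the initial acceleration determined by \eqref{NS}. The approximation $u_0+tv_1$ leaves a smooth residual of order $t$. Therefore $v-u_0-tv_1$ has norm $O(t^{1/2+1/q})$ in $W^{2,1}_q$ on $(0,t)$.

The Lagrangian system keeps its form when the labels are composed with flows of smooth vector fields tangent to the boundary, and when time is rescaled. By the implicit function theorem, the fixed point depends smoothly on these parameters and on the data. Differentiating in the parameters shows that the same bound holds after applying any number of tangent fields and of the operator $t\pa_t$.

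This gives c). It also shows that, for $t>0$, the boundary and the boundary velocity are smooth and all material derivatives of $u$ belong to $W^{2,q}$. Elliptic regularity for the Stokes system then gives b) by induction.

\end{document}
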